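\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\End}{\mathrm{End}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

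\title[Quantization of dynamical $r$-matrices]{Quantization of dynamical $r$-matrices via iterated integrals and configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct integrals over configuration spaces of directed graphs with legs on piecewise linear braids, and we establish Stokes' theorem for them. From the behaviour of these integrals at large scales we deduce the conjecture that every classical dynamical $r$-matrix on a finite dimensional weight module can be quantized.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a finite dimensional complex Lie algebra and $\h\subset\g$ an abelian subalgebra with basis $h_i$. Let $\KK$ be the field of meromorphic functions on a connected open subset of $\h^*$, and $\p_i$ the partial derivatives in the coordinates $\lambda_i=\lambda(h_i)$. A {\em classical dynamical $r$-matrix} is an element $r\in\KK\otimes\g\otimes\g$ of weight zero (i.e., invariant under $\h$) for which\footnote{Repeated indices are summed over, and superscripts indicate tensor factors.}
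\begin{equation}\label{eq:CD}
\CD(r):=h_i^{(1)}\p_ir^{23}-h_i^{(2)}\p_ir^{13}+h_i^{(3)}\p_ir^{12}
+[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]
\end{equation}
vanishes. This condition is the classical limit of the {\em quantum dynamical Yang--Baxter equation} of Gervais--Neveu~\cite{GN} and Felder~\cite{Fe},
\begin{equation}\label{eq:QD}
R^{12}(\lambda-\hbar h^{(3)})\,R^{13}(\lambda)\,R^{23}(\lambda-\hbar h^{(1)})
=R^{23}(\lambda)\,R^{13}(\lambda-\hbar h^{(2)})\,R^{12}(\lambda).
\end{equation}
Here $R(\lambda-\hbar h^{(a)})$ stands for $\exp(-\hbar h_i^{(a)}\p_i)R$. A {\em quantization} of $r$ is a solution of~\eqref{eq:QD} of weight zero which is a formal power series $R=1-\hbar r+O(\hbar^2)$.

The classical equation was studied systematically by Etingof and Varchenko~\cite{EV}. For $\h=0$, quantizations exist by the work of Etingof and Kazhdan~\cite{EK}. It is conjectured that they also exist in the dynamical case, for every solution acting on a finite dimensional semisimple $\h$-module; see the lectures~\cite{ES} and Etingof's ICM address~\cite{Et}. We prove this conjecture as a consequence of the following result.

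\begin{theorem}\label{thm:main}
Let $r$ be a classical dynamical $r$-matrix. Assume that $\h$ acts semisimply on $\g$, or that $r+r^{21}$ is constant. Then $r$ has a quantization
$$
R\in\bigl(\KK\otimes U(\g)\otimes U(\g)\bigr)[[\hbar]].
$$
If $r+r^{21}$ is constant, then the coefficients of $R$ are polynomials in the components of $r$ and their derivatives.
\end{theorem}

The quantization is given by the formula~\eqref{eq:R} in terms of absolutely convergent integrals. Passing to matrices, we obtain the conjectured statement.

\begin{cor}\label{cor:main}
Let $\h$ be a finite dimensional abelian Lie algebra, $V$ a finite dimensional semisimple $\h$-module, and $r\in\KK\otimes\End_\h(V\otimes V)$ a solution of $\CD(r)=0$. Then $r$ has a quantization $R\in(\KK\otimes\End_\h(V\otimes V))[[\hbar]]$.
\end{cor}

\begin{remark}
The closest earlier results known to us concern {\em skew-symmetric} solutions. These were quantized by Xu~\cite{Xu} under a splittability hypothesis, and by Calaque~\cite{Ca} when they are formal in $\lambda$ and $\h$ has an invariant complement. Theorem~\ref{thm:main} needs neither hypothesis for skew-symmetric $r$. Beyond the skew-symmetric case, quantizations were known for special classes, such as solutions for semisimple $\g$~\cite{ESS}, completely degenerate solutions~\cite{EN}, and the solutions treated in~\cite{EE}. The papers~\cite{Ca,EE} allow nonabelian $\h$. We treat neither this case nor spectral parameters, and we make no claim about convergence in $\hbar$.
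\end{remark}

\begin{remark}
The method is adapted from the work of Cieliebak and Volkov~\cite{CV} on string topology. They combine Chen's iterated integrals~\cite{Ch} and propagators into integrals over graphs with special vertices. They compactify the configuration spaces as semi-analytic sets without asking for transversality, and apply Stokes' theorem in the form due to Paw\l ucki~\cite{Pa}. Faces of Chen's simplex then cancel against collapsing edges, and hidden faces contribute nothing. We follow this scheme, with braids in $\C\times\R$ in place of loops. Since we also need uniformity in a scale parameter, we control the hidden faces by a direct semi-algebraic estimate. The main new ingredient is a class of edges which drift horizontally. At large scales they produce exactly the shifts $\lambda-\hbar h^{(a)}$ in~\eqref{eq:QD}.
\end{remark}

\begin{remark}
Several further ideas are borrowed. That $R$-matrices should arise from crossing Wilson lines is explained in~\cite{CWY,Aa}. Propagators supported in a half space were used in~\cite{MW} to quantize Lie bialgebras. Our propagator is a heat kernel version of the logarithmic one in~\cite{ARTW}; see~\cite{GW,BG} for related forms and their vanishing properties. The description of dynamical $r$-matrices by Lie algebroids goes back to~\cite{EV,BK}, and the twisting in~\S\ref{ss:master} is that of~\cite{Ro}.
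\end{remark}

{\bf Structure of the paper. }
The argument has four parts.

{\em I. Algebra (\S\ref{sec:alg}). }
We encode $r$ in two odd elements of a Poisson superalgebra which satisfy a master equation.

{\em II. Graphs (\S\ref{sec:graphs}). }
These elements assign weights to directed graphs, and the master equation becomes a cancellation rule for the weights.

{\em III. Analysis (\S\ref{sec:analysis}). }
We associate differential forms to graphs, prove that their integrals converge, and estimate them near the hidden faces.

{\em IV. Proof (\S\ref{sec:proof}). }
We show that the weighted sum of the integrals is invariant under deformations of the braid, and we compute its limit when the braid is enlarged. Comparing two braids yields~\eqref{eq:QD}.

\section{Dynamical $r$-matrices and the master equation}\label{sec:alg}

In this section we attach to $r$ the data from which the graph weights are built. From now on $r$ is as in Theorem~\ref{thm:main}, and we set
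$$
\Om:=r+r^{21},\qquad \rho:=r-\tfrac12\Om,\qquad A:=U(\g).
$$
The only property of $\KK$ used in this paper is that it is a field extension of $\C$ with commuting $\C$-linear derivations $\p_i$.

\subsection{The stabilizer of the symmetric part}

Let $\EE_0$ be the $\KK$-vector space spanned by $\g$ and the $\p_i$. It is a Lie algebroid with the bracket
$$
[Y+u,Y'+u']=[Y,Y']+Yu'-Y'u+[u,u']
$$
for $Y,Y'$ in the span of the $\p_i$ and $u,u'\in\KK\otimes\g$. We write $\pr(Y+u):=u$. The element $Y+u$ acts on $\KK\otimes\g^{\otimes k}$ as $Y+\mathrm{ad}_u$. Let $\EE\subset\EE_0$ be the subalgebroid annihilating $\Om$, and set
$$
\EE':=\EE\cap(\KK\otimes\g),\qquad \tilde r:=r+h_i\otimes\p_i-\p_i\otimes h_i .
$$
Note that $\h\subset\EE'$. Tensor products of these spaces are taken over $\KK$.

\begin{lemma}\label{lem:frame}
(a) We have $\tilde r\in\EE\otimes\EE$ and $\Om\in\EE'\otimes\EE'$.

(b) There is a basis $e_\alpha$ of $\EE'$, containing the $h_i$, in which all $\mathrm{ad}_{h_j}$ have constant matrices. Moreover, there are $\hat\p_i\in\EE$ with $\hat\p_i-\p_i\in\KK\otimes\g$ and $[h_j,\hat\p_i]=0$.
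\end{lemma}

\begin{proof}
Symmetrizing $\CD(r)=0$ in the first two and in the last two factors gives
$$
[r^{13}+r^{23},\Om^{12}]-h_i^{(3)}\p_i\Om^{12}=0,\qquad
[r^{12}+r^{13},\Om^{23}]+h_i^{(1)}\p_i\Om^{23}=0.
$$
Since $\h\subset\EE$, these equations say that $\tilde r\in\EE\otimes\EE_0$ and $\tilde r\in\EE_0\otimes\EE$. As $\Om=\tilde r+\tilde r^{21}$, part (a) follows.

If $\Om$ is constant, then $\EE'$ has a constant basis and we take $\hat\p_i=\p_i$. Suppose instead that $\h$ acts semisimply. Then $\EE$ and $\EE'$ are sums of weight spaces, and we choose the $e_\alpha$ to be weight vectors. Contracting $\tilde r$ with functionals dual to the $h_i$ shows that each $\p_i$ has a lift to $\EE$. Its component of weight zero is the desired $\hat\p_i$.
\end{proof}

Together, the $e_\alpha$ and $\hat\p_i$ form a basis $E_I$ of $\EE$, and
\begin{equation}\label{eq:rtilde}
\tilde r-h_i\otimes\hat\p_i+\hat\p_i\otimes h_i\in\EE'\otimes\EE'.
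\end{equation}

\subsection{The master equation}\label{ss:master}

Let $\WW$ be the free graded commutative $\KK$-algebra on variables $X_I,X_I^*$ of degree $1$ and $\lambda_i^*$ of degree $2$. We write $x_\alpha$ and $\theta_i$ for the variables $X_I$ corresponding to $e_\alpha$ and $\hat\p_i$. For $E=f^IE_I$ we set $X_E:=f^IX_I$, and for $T\in\EE^{\otimes k}$ we set $\la T\ra:=T^{I_1\dots I_k}X_{I_1}\cdots X_{I_k}$. Define
$$
F\circ G:=\Bigl(F\frac{\overleftarrow\p}{\p X_I^*}\Bigr)\Bigl(\frac{\overrightarrow\p}{\p X_I}G\Bigr)+\frac{\p F}{\p\lambda_i^*}\,\p_iG,
\qquad \{F,G\}:=F\circ G-(-1)^{|F||G|}G\circ F,
$$
where $\p_i$ acts on the coefficients. This is a Poisson bracket of degree $-2$. We extend these operations to $\WW\otimes_\C A$ and consider
$$
\mu:=-\tfrac12X_{[E_I,E_J]}X_I^*X_J^*+\theta_i^*\lambda_i^*.
$$
We use the following standard facts, see~\cite{Ro}. The operator $\{\mu,\cdot\}$ acts on polynomials in the $X_I^*$ as the Lie algebroid differential, and $\{\mu,\mu\}=0$. For polynomials $F,G$ in the $X_I$, the expression $\{F,\{G,\mu\}\}$ is their Schouten bracket, up to a sign depending only on the degrees.

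\begin{prop}\label{prop:master}
There exist $S\in\WW$ of degree $3$ and $L\in\WW\otimes A$ of degree $1$, both invariant under $\h$, such that
\begin{equation}\label{eq:master}
S\circ S=0,\qquad S\circ L+L\circ S+L^2=0,\qquad L^{(1)}\circ L^{(2)}=r^{12}.
\end{equation}
They have the form
\begin{align}
S&=\theta_i^*\lambda_i^*+X_{h_i}\lambda_i^*+X_{[e_\alpha,h_i]}\,x_\alpha^*\,\theta_i+S',\label{eq:S}\\
L&=-\theta_ih_i+L'.\label{eq:L}
\end{align}
Here the displayed terms have constant coefficients, $S'$ is a combination of monomials $x_\alpha X_I^*X_J^*$ and $x_\alpha x_\beta X_I^*$, and $L'$ is linear in the $x_\alpha$ and $X_I^*$.
\end{prop}

\begin{proof}
{\bf Step 1. }
By Lemma~\ref{lem:frame}, the tensor $\Phi:=[\Om^{13},\Om^{23}]$ lies in $\EE'^{\otimes3}$, is totally antisymmetric, and is annihilated by $\EE$. Set $\xi:=X_I^*\,\pr E_I$ and $\chi:=\Om^{\alpha\beta}x_\alpha e_\beta$. Then
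$$
\{\mu,\xi\}\stackrel{(1)}{=}-\xi^2,\quad
\{\mu,\chi\}\stackrel{(2)}{=}-\xi\chi-\chi\xi,\quad
\{\mu,\la\Phi\ra\}\stackrel{(3)}{=}0,\quad
\{\la\Phi\ra,\xi\}\stackrel{(4)}{=}6\chi^2.
$$
Equality (1) restates the definition of the bracket on $\EE_0$. For (2) and (3), note that $\{\mu,\la T\ra\}=X_I^*\la E_I\cdot T\ra$ for $T\in\EE'^{\otimes k}$, and use that $\EE$ annihilates $\Om$ and $\Phi$. In (4) both sides equal $3\Phi^{\alpha\beta\gamma}x_\alpha x_\beta e_\gamma$. Hence
$$
S_0:=\mu-\tfrac1{24}\la\Phi\ra,\qquad L_0:=\xi+\tfrac12\chi
$$
satisfy $\{S_0,S_0\}=0$ and $\{S_0,L_0\}+L_0^2=0$.

{\bf Step 2. }
Let $P:=\frac12\la\tilde r\ra$. The Poisson automorphism $\exp\{P,\cdot\}$ fixes $\KK$ and the $X_I$, and it acts by
\begin{equation}\label{eq:subst}
X_J^*\mapsto X_J^*+(\tilde r-\tfrac12\Om)^{IJ}X_I,\qquad \lambda_i^*\mapsto\lambda_i^*-\p_iP.
\end{equation}
Let $S$ and $L$ be the images of $S_0$ and $L_0$. They are invariant under $\h$ and satisfy the first two equations in~\eqref{eq:master}. We have $L=\xi+\tilde r^{IJ}X_I\,\pr E_J$. This gives the third equation and, by~\eqref{eq:rtilde}, the form~\eqref{eq:L}.

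Next we expand $S$ using~\eqref{eq:rtilde}, Lemma~\ref{lem:frame}(b) and $[E_I,E_J]\in\EE'$. The terms containing a starred variable have the form~\eqref{eq:S}. The remaining terms add up to
\begin{equation}\label{eq:rest}
\tfrac12\{P,\{P,\mu\}\}-\tfrac1{24}\la\Phi\ra .
\end{equation}

{\bf Step 3. }
It remains to show that~\eqref{eq:rest} vanishes. Its first term is a Schouten bracket, so we may compute it in $\EE_0$, using the basis formed by the $\p_i$ and a basis of $\g$. In the substitution~\eqref{eq:subst}, the terms containing a variable $\theta_i$ then cancel because $\h$ is abelian and $\rho$ has weight zero. What is left is
$$
-\tfrac12\la[\rho^{13},\rho^{23}]\ra-\tfrac12\la h_i\otimes\p_i\rho\ra=-\tfrac16\la\CD(\rho)\ra .
$$
Now expand $\CD(\rho+\frac12\Om)$. The terms linear in $\Om$ form a sum of tensors each of which is symmetric in two factors, so $\la\cdot\ra$ annihilates them. The terms quadratic in $\Om$ add up to $\frac14\Phi$. Thus~\eqref{eq:rest} equals $-\frac16\la\CD(r)\ra=0$.
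\end{proof}

\section{Graphs}\label{sec:graphs}

In this section we define the weights of graphs and derive the cancellation rule needed for Stokes' theorem. We fix a number $m\ge1$ of strands.

\subsection{Basic definitions}

A {\em graph} $\Gamma$ has vertices $1,\dots,N$. Each vertex $k$ is either a {\em bulk vertex} or a {\em leg} on a strand $a(k)\in\{1,\dots,m\}$. Each edge runs from a smaller vertex (its tail) to a larger one (its head), and it has one of the types $x$, $\theta$, $\lambda$. Multiple edges are allowed. We call $\Gamma$ {\em admissible} if each vertex matches a term of~\eqref{eq:S} or~\eqref{eq:L}, i.e., if it is of one of the following kinds.
\begin{itemize}
\item[(i)] A {\em sink}: a bulk vertex whose only edges are an incoming $\theta$-edge and an incoming $\lambda$-edge.
\item[(ii)] A bulk vertex whose only edges are an incoming $\lambda$-edge and an outgoing $x$-edge.
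\item[(iii)] A bulk vertex whose only edges are an incoming $x$-edge, an outgoing $x$-edge and an outgoing $\theta$-edge.
\item[(iv)] A bulk vertex with three edges of types $x$ or $\theta$, of which one or two are incoming and the others are outgoing $x$-edges.
\item[(v)] A {\em bare leg}: a leg whose only edge is an outgoing $\theta$-edge.
\item[(vi)] A leg with one edge, which is an outgoing $x$-edge or an incoming $x$- or $\theta$-edge.
\end{itemize}
Vertices of kinds (iv) and (vi) may have in addition any number of outgoing $\lambda$-edges.

{\bf Paths. }
Every bulk vertex of an admissible graph has an incoming edge. Every bulk vertex other than a sink has an outgoing $x$-edge, whose head is not a sink. Consequently,
\begin{equation}\label{eq:path}
\text{each edge not ending at a sink lies on a directed path from a leg to a leg.}
\end{equation}
In particular, each connected component contains a leg.

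{\bf Degrees. }
Give the tail of a $\lambda$-edge degree $0$, its head degree $2$, and all other ends of edges degree $1$. Then the total degree is $3$ at each bulk vertex and $1$ at each leg. For the numbers $\mathsf e,\mathsf b,\mathsf l$ of edges, bulk vertices and legs we thus have
\begin{equation}\label{eq:count}
2\mathsf e=3\mathsf b+\mathsf l,\qquad\text{so}\qquad N=2(\mathsf e-\mathsf b).
\end{equation}
We denote by $\GG_n$ the finite set of admissible graphs with $N=2n$ vertices.

{\bf Cycles. }
Let $H=H_\Gamma$ be the lattice of integral $1$-chains $c=\sum c_ee$ whose boundary $\p c$ is supported on the legs. For $\Gamma\in\GG_n$ it has rank $\mathsf e-\mathsf b=n$. A {\em circuit} is an element of $H$ which becomes an embedded cycle when all legs are identified.

\subsection{Weights}

Consider $N$ copies of $\WW$. In the $k$-th copy, let $\Theta_k:=S$ if $k$ is a bulk vertex, and $\Theta_k:=L^{(a(k))}$ if it is a leg. To an edge $e$ from $j$ to $k$ we associate, according to its type, the even operator
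$$
D_e:=\frac{\p}{\p x_\alpha^{(j)}}\frac{\p}{\p x_\alpha^{*(k)}},\qquad
\frac{\p}{\p\theta_i^{(j)}}\frac{\p}{\p\theta_i^{*(k)}},\qquad\text{or}\qquad
\p_i^{(j)}\frac{\p}{\p\lambda_i^{*(k)}}.
$$
The {\em weight} of $\Gamma$ is
$$
w_\Gamma:=\frac1{\mathrm{aut}(\Gamma)}\Bigl(\prod_eD_e\Bigr)\bigl(\Theta_N\cdots\Theta_1\bigr)\Big|_0\ \in\KK\otimes A^{\otimes m}.
$$
Here $\mathrm{aut}(\Gamma)$ is the product of the factorials of the edge multiplicities, and $|_0$ means that we set all variables to zero and multiply the coefficients. By Proposition~\ref{prop:master}, $w_\Gamma$ is invariant under $\h$ and vanishes unless $\Gamma$ is admissible.

For $1\le k<N$ we distinguish three cases.
\begin{itemize}
\item[(A)] The vertices $k,k+1$ are not joined by an edge and are not legs on the same strand. Exchanging them gives a graph $\Gamma'$.
\item[(B)] They are joined by exactly one edge and are not both legs, or they are legs on the same strand and not joined by an edge. Merging them, and contracting the edge if there is one, gives a graph $\Gamma/k$. The merged vertex is a leg if one of $k,k+1$ is.
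\item[(C)] The edges between them contain a circuit.
\end{itemize}

\begin{lemma}\label{lem:cancel}
In case (A) we have $w_{\Gamma'}=-w_\Gamma$. In case (B), the sum of $w_\Gamma$ over all $\Gamma$ with a given $\Gamma/k$ is zero.
\end{lemma}

\begin{proof}
In case (A) the elements $\Theta_k$ and $\Theta_{k+1}$ anticommute. In case (B), the Leibniz rule shows that the sum is the weight of $\Gamma/k$, computed with $S\circ S$ at the merged vertex if it is a bulk vertex, and with $S\circ L+L\circ S+L^2$ if it is a leg. Both vanish by~\eqref{eq:master}.
\end{proof}

\section{Integrals over configuration spaces}\label{sec:analysis}

In this section we define the integrals and prove the estimates on which the rest of the paper depends.

\subsection{The form associated to a graph}\label{ss:form}

A {\em braid} $\gamma$ consists of piecewise linear functions $f_1,\dots,f_m:\R\to\R$ with finitely many break points, and heights $b_1>\dots>b_m$. Its $a$-th strand is the graph in $\C\times\R$ of
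$$
\gamma_a(t):=f_a(t-b_a)+\ii(t-b_a).
$$
This strand lies in the plane $t-\Im z=b_a$, so the strands are disjoint. Their projections $\Re z=f_a(\Im z)$ form the {\em diagram} of $\gamma$.

By a {\em deformation} we mean the linear interpolation, with parameter $u\in[0,1]$, between two braids in one of the following situations.
\begin{itemize}
\item[(I)] The heights agree, and the functions $f_a$ agree outside a bounded interval.
\item[(II)] Both braids have the same diagram, which consists of two crossing straight lines.
\end{itemize}

Fix $\Gamma\in\GG_n$ and consider the simplex
$$
\Delta:=\{t_1\le\dots\le t_N\}\subset\R^N,\qquad N=2n,
$$
oriented by $dt_1\wedge\dots\wedge dt_N$. For a deformation we work on $\Delta\times[0,1]$ instead. An edge $e$ from $j$ to $k$ has {\em length} $s_e:=t_k-t_j$, and {\em drift} $d_e:=1$ if it is a $\lambda$-edge and $d_e:=0$ otherwise. For $c,c'\in H$ we set
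$$
\Lambda(c,c'):=\sum_es_ec_ec'_e,\qquad
\zeta(c):=\sum_{\text{legs }k}(\p c)_k\,\gamma_{a(k)}(t_k)-\sum_ed_es_ec_e,\qquad
|c|:=\sum_es_e|c_e|.
$$
Let $\sys$ be the minimum of $|c|$ over $0\ne c\in H$. It is attained at a circuit. Where $\sys>0$, the form $\Lambda$ is positive definite, and we define the {\em current} $y=\sum y_ee\in H\otimes\C$ and the {\em energy} $q$ by
$$
\Lambda(y,c)=\overline{\zeta(c)}\quad\text{for all }c\in H,\qquad q:=\zeta(y)=\sum_es_e|y_e|^2.
$$
Given a basis $c_1,\dots,c_n$ of $H\otimes\R$, write $y=y_lc_l$ and $\zeta_l=\zeta(c_l)$. The $2n$-form
$$
\om_\Gamma:=\bigwedge_{l=1}^n\frac{dy_l\wedge d\zeta_l}{2\pi\ii}
$$
does not depend on the basis. Since $q=y_l\zeta_l$, we have $dq\wedge\om_\Gamma=0$. Hence
\begin{equation}\label{eq:closed}
d\bigl(\phi(q)\,\om_\Gamma\bigr)=0\quad\text{for every smooth function }\phi .
\end{equation}

By the definition of $y$, there are unique {\em positions} $z_k\in\C$ such that $z_k=\gamma_{a(k)}(t_k)$ for each leg, and $z_k-z_j=d_es_e+s_e\bar y_e$ for each edge $e$ from $j$ to $k$. On the set $\{q\le C\}$ we have
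\begin{equation}\label{eq:gauss}
|z_k-z_j-d_es_e|\le\sqrt{Cs_e},\qquad |\zeta(c)|\le\sqrt{C|c|}\quad\text{for each circuit }c.
\end{equation}
The second estimate is the Cauchy--Schwarz inequality for $\Lambda$.

\begin{remark}
The following interpretation is not needed for the proofs. Place on each edge the propagator $\frac1{2\pi\ii}e^{-|z|^2/s}\,d(\bar z/s)\wedge dz$, with $s=s_e$ and $z=z_k-z_j-d_es_e$. Then $e^{-q}\om_\Gamma$ results from integrating the product of these propagators over the horizontal positions of the bulk vertices. The closure of the graph of $y$ plays the role of the proper transform in~\cite{CV}, and its hidden faces lie over $\{\sys=0\}$.
\end{remark}

\subsection{Estimates at bounded energy}

In this subsection we fix $C\ge1$ and consider points with $\sys>0$ and $q\le C$. The constants in $O(\cdot)$ depend only on $C$, $\Gamma$, the heights, and a Lipschitz constant for the $f_a$.

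\begin{lemma}\label{lem:current}
We have $y_e=O(1)$ for all edges $e$.
\end{lemma}

\begin{proof}
We first show that $|\zeta(c)|\le M|c|$ for all circuits $c$, with $M=O(1)$. If $c$ is closed or has both ends on one strand, this follows from the Lipschitz bound. Suppose that $c$ joins two strands whose heights differ by $\beta>0$. Then $|\Im\zeta(c)|\ge\beta-|c|$. Together with~\eqref{eq:gauss} this bounds $|c|$ from below, and then~\eqref{eq:gauss} gives the claim.

Let $J$ be the real or imaginary part of $y$. Write $J$ as a positive combination of at most $\mathsf e$ circuits which traverse each of their edges in the direction of $J$. For each of these circuits $c$,
$$
\sum_{e\in c}s_e|J_e|=\Lambda(J,c)\le|\zeta(c)|\le M\sum_{e\in c}s_e .
$$
So $c$ contains an edge with $|J_e|\le M$, and its coefficient in $J$ is at most $M$. Hence $|J_e|\le\mathsf eM$ for all $e$.
\end{proof}

{\bf Clusters and roots. }
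The {\em clusters} of $\Gamma$ are the connected components left after deleting the sinks. Each of them contains a leg. Consider a sink whose $\lambda$-edge has tail $v$ and whose $\theta$-edge has tail $w$. We regard it as an arrow from the cluster of $v$ to that of $w$. A {\em root} is a strongly connected component of the resulting directed graph which no arrow enters from outside. We view a root as the set $K$ consisting of the vertices of its clusters and the sinks of its arrows. Every cluster can be reached along arrows from a root. The only edges between a root $K$ and its complement are $\lambda$-edges with tail in $K$.

\begin{lemma}\label{lem:cluster}
(a) Each cluster has diameter $O(1)$ in $\C\times\R$, and its vertices satisfy $t_k=\Im z_k+O(1)$.

(b) For a sink as above, let $s$ and $s'$ be the lengths of its $\lambda$-edge and $\theta$-edge. Then $s'$ and $z_w-z_v$ are both equal to $s+O(1+\sqrt s)$.

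(c) Each root has diameter $O(1)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:gauss}, the function $t-\Im z$ increases along an edge by at least $s_e-\sqrt{Cs_e}\ge(s_e-C)/2$. At a leg it equals one of the heights. So the edges on a directed path from a leg to a leg have length $O(1)$. Part (a) now follows from~\eqref{eq:path} and~\eqref{eq:gauss}.

For (b), the estimate~\eqref{eq:gauss} gives $z_w-z_v=s+O(\sqrt s+\sqrt{s'})$. By (a),
$$
s-s'=t_w-t_v=\Im(z_w-z_v)+O(1)=O(1+\sqrt s+\sqrt{s'}).
$$
This implies both assertions.

For (c), note that each arrow of a root lies on a directed cycle of arrows. By (a), the differences $z_w-z_v$ along this cycle add up to $O(1)$. By (b), each has real part at least $s/2-O(1)$. So all these $s$ are $O(1)$.
\end{proof}

\subsection{Vanishing and compactness}

\begin{lemma}\label{lem:vanish}
Let $K$ be a root. Suppose that near a given point all legs $k\in K$ satisfy $\gamma_{a(k)}(t_k)=vt_k+g_k+g(u)$, with constants $v,g_k$ and a common function $g$. Then $\om_\Gamma$ vanishes at this point.
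\end{lemma}

\begin{proof}
Set $\Lambda_{ll'}:=\Lambda(c_l,c_{l'})$. Differentiating $\Lambda_{ll'}y_{l'}=\bar\zeta_l$ gives
\begin{equation}\label{eq:beta}
\om_\Gamma=\frac1{\det\Lambda}\bigwedge_l\frac{\beta_l\wedge d\zeta_l}{2\pi\ii},\qquad \beta_l:=d\bar\zeta_l-y_{l'}\,d\Lambda_{ll'}.
\end{equation}
Since only tails of $\lambda$-edges leave $K$, the count~\eqref{eq:count} applies to the subgraph spanned by $K$. So we can choose the basis such that $|K|/2$ of its elements $c_l$ are supported in this subgraph. For these $l$, the functions $\zeta_l$ and $\Lambda_{ll'}$ depend only on the differences $t_j-t_k$ with $j,k\in K$. Thus $|K|$ of the $1$-forms in~\eqref{eq:beta} lie in a space of dimension $|K|-1$.
\end{proof}

\begin{lemma}\label{lem:compact}
For each braid or deformation and each $C$, the set $\{q\le C,\ \om_\Gamma\neq0\}$ is bounded.
\end{lemma}

\begin{proof}
Two ends of strands on the same side are either parallel or diverge. By Lemma~\ref{lem:cluster}(c), a root outside a sufficiently large ball therefore has all its legs on mutually parallel ends. Lemma~\ref{lem:vanish} applies to it: in a deformation of type (I) the ends are fixed, and in one of type (II) the legs lie on a single line, which is translated. So where $\om_\Gamma\ne0$, all roots lie in a bounded set.

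Consider now a sink for which $v$ lies in a bounded set. The vertex $w$ is at bounded distance from a strand, so $|\Re z_w|$ is at most a constant times $1+|\Im z_w|$. By Lemma~\ref{lem:cluster}(b), the length $s$ is then at most a constant times $1+\sqrt s$, hence bounded. Following the arrows from the roots, we conclude that all vertices lie in a bounded set.
\end{proof}

\subsection{Hidden faces and convergence}

We use two facts from semi-algebraic geometry, see~\cite{BCR}. In a semi-algebraic family of maps, the number of isolated points in a fibre is uniformly bounded. A semi-algebraic function on a half line is eventually bounded by a polynomial.

\begin{lemma}\label{lem:mass}
Let $(y,\zeta):Y\to\C^{2n}$ be a semi-algebraic map from a set of dimension $2n$. Suppose that all its components are bounded by $M$, and that $|\zeta_1|\le\varepsilon$. Then
$$
\int_Y\Bigl|\bigwedge_ldy_l\wedge d\zeta_l\Bigr|\le\mathrm{const}\cdot\varepsilon M^{2n-1},
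$$
with a constant which is uniform in semi-algebraic families.
\end{lemma}

\begin{proof}
Splitting into real and imaginary parts writes the form as a sum of $4^n$ Jacobians of maps to $\R^{2n}$. Each of these maps has its image in a box of volume $2^{2n}\varepsilon M^{2n-1}$. Now apply the area formula and the bound on the fibres.
\end{proof}

\begin{cor}\label{cor:hidden}
(a) For a braid, the integral of $|\om_\Gamma|$ over $\{q\le C\}$ is finite and grows at most polynomially in $C$.

(b) For fixed $C$, the integral of $|\om_\Gamma|$ over $\{q\le C,\ \sys<\delta\}$ is $O(\sqrt\delta)$. For a deformation, the same holds for the integral over $\{q\le C,\ \sys=\delta\}\subset\Delta\times[0,1]$.
\end{cor}

\begin{proof}
By Lemmas~\ref{lem:current} and~\ref{lem:compact}, $y$ and $\zeta$ are bounded on $\{q\le C,\ \om_\Gamma\ne0\}$. The least bound is a semi-algebraic function of $C$, so (a) follows from Lemma~\ref{lem:mass}. For (b), cover the domain by the finitely many sets on which a given circuit $c$ has $|c|\le\delta$. On such a set choose a basis with $c_1=c$. Then $|\zeta_1|\le\sqrt{C\delta}$ by~\eqref{eq:gauss}, and Lemma~\ref{lem:mass} applies.
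\end{proof}

For $\phi\in C_c^\infty(\R)$ or $\phi(q)=e^{-q}$ we can thus define
\begin{equation}\label{eq:Z}
Z^\phi(\gamma):=\sum_{n\ge0}\hbar^n\sum_{\Gamma\in\GG_n}w_\Gamma\int_\Delta\phi(q)\,\om_\Gamma\ \in(\KK\otimes A^{\otimes m})[[\hbar]],
\end{equation}
where the empty graph contributes $\phi(0)$. This element has weight zero. For $\phi(q)=e^{-q}$ we denote it by $Z(\gamma)$.

\subsection{The local models}\label{ss:local}

For a single strand with one corner, at which the slope of $f_1$ changes from $\kappa$ to $\kappa'$, we denote $Z(\gamma)$ by $W_{\kappa,\kappa'}$. For two straight lines with $f_1(\tau)=-\tau$ and $f_2(\tau)=\tau$, we denote it by $T$.

\begin{lemma}\label{lem:first}
We have $T=1-\hbar r+O(\hbar^2)$ and $W_{\kappa,\kappa'}W_{\kappa',\kappa}=1+O(\hbar^2)$.
\end{lemma}

\begin{proof}
The graphs in $\GG_1$ consist of one $x$- or $\theta$-edge, from a leg on some strand $a'$ to a leg on some strand $a$. Both types have the same form $\om$, with $\zeta=\gamma_a(t_2)-\gamma_{a'}(t_1)$. For $a\ne a'$ their weights add up to $r^{aa'}$ by~\eqref{eq:master}.

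Consider the two lines. For $a=a'$ the form vanishes by Lemma~\ref{lem:vanish}. For $a\neq a'$, the function $\zeta$ is an affine coordinate on the half plane $\Delta$, and $e^{-q}$ decays at the boundary and at infinity. Away from $\zeta=0$ we have
$$
e^{-q}\om=-\frac1{2\pi\ii}\,d\Bigl(e^{-q}\,\frac{d\zeta}\zeta\Bigr).
$$
So the integral is the signed number of zeros of $\zeta$ in $\Delta$. Since $\Im\zeta=t_2-t_1-b_a+b_{a'}$, there is a zero only for $(a,a')=(1,2)$. In this case $d\zeta=(\ii-1)\,dt_2-(\ii+1)\,dt_1$ reverses the orientation, and the integral is $-1$.

For a corner at $t=0$, the map $(t_1,t_2)\mapsto(-t_2,-t_1)$ reverses the orientation of $\Delta$ and exchanges the forms for $(\kappa,\kappa')$ and $(\kappa',\kappa)$. So the terms of order $\hbar$ in the two corners are opposite.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In~\S\ref{ss:main} we derive Theorem~\ref{thm:main} and Corollary~\ref{cor:main} from two propositions. These are proved in~\S\ref{ss:inv} and~\S\ref{ss:limit}.

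\subsection{The main theorem}\label{ss:main}

The first proposition is the consequence of Stokes' theorem.

\begin{prop}\label{prop:inv}
Braids related by a deformation have the same $Z^\phi$ for all $\phi\in C_c^\infty(\R)$, and hence the same $Z$.
\end{prop}

In particular, $T$ does not depend on the heights $b_1>b_2$.

The second proposition describes large braids. The {\em singular points} of a diagram are its corners and crossings. We call a braid {\em generic} if its projected strands meet only in transverse double points away from the corners, and the singular points have distinct imaginary parts. For a singular point $p$, extend the straight pieces adjacent to $p$ to infinity. We denote by $Z_p$ the value of $Z$ on the resulting braid, placed in the tensor factors of the strands through $p$. We denote by $h^{(p)}$ the sum of $h^{(a)}$ over all strands $a$ which meet the ray $p+\R_{>0}$. Finally, let $\gamma^\ell$ be the braid with the same heights as $\gamma$ whose diagram is enlarged by the factor $\ell$.

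\begin{prop}\label{prop:limit}
Let $\gamma$ be generic, with singular points $p_1,\dots,p_k$ ordered by increasing imaginary part. There are measures $\nu_n$ on $[0,\infty)$ of polynomial growth, each with values in a finite dimensional subspace of $\KK\otimes A^{\otimes m}$, such that
$$
\lim_{\ell\to\infty}Z^\phi(\gamma^\ell)=\sum_n\hbar^n\int\phi\,d\nu_n\qquad\text{for all }\phi\in C_c^\infty(\R),
$$
and
\begin{equation}\label{eq:product}
\sum_n\hbar^n\int e^{-q}\,d\nu_n=Z_{p_k}\bigl(\lambda-\hbar h^{(p_k)}\bigr)\cdots Z_{p_1}\bigl(\lambda-\hbar h^{(p_1)}\bigr).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:inv} and~\ref{prop:limit}]
Consider the following {\em swap} of two strands. The function $f_2$ rises from $0$ to $1$ with slope $1$ on $[0,1]$, the function $f_1$ falls from $1$ to $0$ with slope $-1$ on $[\frac14,\frac54]$, and both are constant elsewhere. This braid is generic, with four corners and one crossing. Its product~\eqref{eq:product} is
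\begin{equation}\label{eq:R}
R:=W^{(1)}_{-1,0}(\lambda-\hbar h^{(2)})\;W^{(2)}_{1,0}(\lambda)\;T(\lambda)\;W^{(1)}_{0,-1}(\lambda)\;W^{(2)}_{0,1}(\lambda-\hbar h^{(1)}).
\end{equation}
This element has weight zero, and $R=1-\hbar r+O(\hbar^2)$ by Lemma~\ref{lem:first}.

Now take three strands, numbered $3,2,1$ from left to right, starting at $\Re z=0,1,2$. Let $\gamma$ perform successively a swap of the left pair, the right pair, and the left pair. Let $\gamma'$ perform a swap of the right pair, the left pair, and the right pair. In each swap the strand with the smaller number moves to the left, and the third strand is straight. If the third strand $a$ lies to the right, then all five factors in~\eqref{eq:R} acquire the additional shift $-\hbar h^{(a)}$. Otherwise they are unchanged. Therefore, the product~\eqref{eq:product} equals the left hand side of~\eqref{eq:QD} for $\gamma$, and the right hand side for $\gamma'$.

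For each $\ell$, the braids $\gamma^\ell$ and $\gamma'^\ell$ are related by a deformation of type (I). By Proposition~\ref{prop:inv}, the measures $\nu_n$ for $\gamma$ and $\gamma'$ agree. So the two products agree, which is~\eqref{eq:QD}.

If $\Om$ is constant, we have chosen $e_\alpha$ constant and $\hat\p_i=\p_i$. Then the coefficients of $S$ and $L$, and thus all weights, are polynomials in the components of $r$ and their derivatives.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Choose the basis $h_i$ such that some of its elements act by zero on $V$, and the others map to a basis of the image $\bar\h\subset\End(V)$. The former drop out of~\eqref{eq:CD} and~\eqref{eq:QD}. The algebra $\bar\h$ acts semisimply on $\g=\End(V)$. So Theorem~\ref{thm:main} applies to $(\g,\bar\h)$ and the field $\KK$ with the remaining derivations. We take the image of $R$ under $U(\g)\to\End(V)$.
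\end{proof}

\subsection{Proof of Proposition~\ref{prop:inv}}\label{ss:inv}

Fix $n\ge1$, $\phi\in C_c^\infty(\R)$ and $\delta>0$. For $\Gamma\in\GG_n$, the set $\{\sys\ge\delta\}\subset\Delta\times[0,1]$ is a polyhedron. The hyperplanes on which a leg passes a break point cut it into finitely many pieces. The map $(y,\zeta)$ is continuous on the polyhedron and smooth on each piece. The form $\phi(q)\om_\Gamma$ is closed by~\eqref{eq:closed}, and it has compact support by Lemma~\ref{lem:compact}. We apply Stokes' theorem on each piece, multiply by $w_\Gamma$, and sum over $\Gamma$. The interior walls cancel, and the other faces contribute as follows.

1. The faces $u=0$ and $u=1$ give the coefficients of $\hbar^n$ in $Z^\phi$ for the two braids, with opposite signs. By Corollary~\ref{cor:hidden}(b), the error due to the truncation is $O(\sqrt\delta)$.

2. The faces $\{\sys=\delta\}$ contribute $O(\sqrt\delta)$, again by Corollary~\ref{cor:hidden}(b).

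3. The boundary orientation of the face $t_k=t_{k+1}$ depends only on $k$. In case (A), the graphs $\Gamma$ and $\Gamma'$ induce the same form and the same function $\sys$ on this face. They cancel by Lemma~\ref{lem:cancel}.

4. In case (B) there is a canonical isomorphism $H_\Gamma\cong H_{\Gamma/k}$. On the face $t_k=t_{k+1}$ it respects $\Lambda$, $\zeta$ and $|\cdot|$, because a contracted edge has length zero and merged legs lie at the same point. So the integral over the face depends only on $\Gamma/k$, and these contributions cancel by Lemma~\ref{lem:cancel}.

5. In case (C) we have $\sys=0$ on the face $t_k=t_{k+1}$, so it does not meet the polyhedron.

Letting $\delta\to0$ proves the assertion for $Z^\phi$. The one for $Z$ follows by dominated convergence from Corollary~\ref{cor:hidden}(a). \qed

\subsection{Proof of Proposition~\ref{prop:limit}}\label{ss:limit}

Fix $\Gamma\in\GG_n$ and $\phi$ with support in $(-\infty,C]$. All $\gamma^\ell$ have the same heights and Lipschitz constants. So Lemmas~\ref{lem:current} and~\ref{lem:cluster} hold uniformly in $\ell$, and below all constants in $O(\cdot)$ are independent of $\ell$. The {\em sites} of a singular point $p$ are $p$ itself and the points at which the ray $p+\R_{>0}$ meets the diagram of $\gamma$. By genericity, the latter are not singular.

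{\bf Step 1: Location of the vertices. }
We claim that the following holds for large $\ell$, at each point with $q\le C$ and $\om_\Gamma\ne0$.
\begin{itemize}
\item Each cluster is either {\em near}, i.e., within $O(1)$ of $\ell p$ for a singular point $p$, or {\em far}, i.e., within $O(\sqrt\ell)$ of $\ell p'$ for a nonsingular site $p'$.
\item Each sink is either short or long. For a {\em short} sink, $v$ and $w$ are at the same site and $s=O(1)$. For a {\em long} one, they are at two sites of the same singular point, the site of $w$ lies at a distance $\varrho>0$ to the right of that of $v$, and $s=\ell\varrho+O(\sqrt\ell)$.
\end{itemize}
The clusters of a root are near. Indeed, otherwise Lemma~\ref{lem:cluster}(c) would place all legs of the root on one straight piece, and $\om_\Gamma$ would vanish by Lemma~\ref{lem:vanish}.

Consider now a sink for which the cluster of $v$ is near or far, at a site of $p$. Recall that $z_w-z_v=s+O(1+\sqrt s)$, and that $z_w$ is within $O(1)$ of the diagram of $\gamma^\ell$. This diagram lies in a region $|\Re z|\le O(\ell+|\Im z|)$. Hence $s=O(\ell)$ and $\Im z_w=\ell\Im p+O(\sqrt\ell)$. So $z_w$ is within $O(\sqrt\ell)$ of $\ell p''$, for a site $p''$ of $p$ which is not to the left of the site of $v$. If the two sites differ, then the sink is long and $w$ is far.

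Suppose that they agree. If $v$ is near, then $z_v$ is within $O(1)$ of $\ell p$, and $z_w$ is within $O(1)$ of a strand through $\ell p$. If $v$ is far, then both are within $O(1)$ of the same straight line. In either case $|\Re(z_w-z_v)|\le O(1+|\Im(z_w-z_v)|)$, which forces $s=O(1)$. So the sink is short, and $w$ is near or far according as $v$ is. The claim follows by induction along the arrows.

{\bf Step 2: Rescaling. }
We fix one of the finitely many assignments of sites to the clusters. The {\em blocks} are the connected components left after deleting the long sinks. They have diameter $O(1)$. We introduce coordinates $\tau,\sigma,\vartheta$ on $\Delta$ by
\begin{align*}
t_k&=\ell\Im p+\tau_k&&\text{for $k$ in a near block at $p$},\\
t_k&=\ell\Im p'+\sqrt\ell\,\sigma_B+\tau_k&&\text{for $k$ in a far block $B$ at $p'$},\\
t_j&=t_v+\ell\varrho_j+\sqrt\ell\,\vartheta_j&&\text{for a long sink $j$},
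\end{align*}
where $\tau_k=0$ for one chosen leg of each far block. By Step 1, it suffices to integrate over a large box in these coordinates which is independent of $\ell$. For large $\ell$, the boxes for different assignments are disjoint.

For a long sink $j$, let $B$ and $B'$ be the blocks of $v$ and $w$. Choose a path $c_j$ from a leg of $B$ through $j$ to a leg of $B'$. The vectors $c_j/\sqrt\ell$, together with bases of the lattices $H_B$ of all blocks, form a basis of $H\otimes\R$. In this basis, $\zeta$ and $\Lambda$ are continuous and piecewise polynomial in the coordinates and in $\epsilon:=\ell^{-1/2}$. At $\epsilon=0$ they are given as follows.
\begin{itemize}
\item The form $\Lambda$ is the direct sum of the forms of the blocks and the numbers $2\varrho_j$.
\item On $H_B$, the functional $\zeta$ is that of the block $B$, with its legs on the local model at $p$ if $B$ is near, and on a straight line if $B$ is far.
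\item On $c_j/\sqrt\ell$ it takes the value $\zeta_j=\mathsf v_{B'}\sigma_{B'}-\mathsf v_B\sigma_B-\vartheta_j$. Here $\mathsf v_B\in\R+\ii$ is the velocity of the strand at a far block $B$, and the term $\mathsf v_B\sigma_B$ is absent if $B$ is near.
\end{itemize}
So at $\epsilon=0$ we obtain the energy and the form
\begin{equation}\label{eq:limitform}
\sum_Bq_B+\sum_j\frac{|\zeta_j|^2}{2\varrho_j},\qquad
\bigwedge_B\om_B\wedge\bigwedge_j\om_j,\quad\text{where}\quad\om_j:=\frac{d\bar\zeta_j\wedge d\zeta_j}{4\pi\ii\,\varrho_j}.
\end{equation}

We claim that the integrals converge to those of~\eqref{eq:limitform}. On $\{\sys\ge\delta\}$ the integrands converge uniformly, and the indicator functions of the inequalities $t_k\le t_{k+1}$ converge almost everywhere. To treat $\{\sys<\delta\}$, note that the components of $y$ in the new basis are bounded on $\{q\le C\}$. For the blocks this is Lemma~\ref{lem:current}. The component along $c_j/\sqrt\ell$ is $\sqrt\ell\,y_e$ for the $\lambda$-edge $e$ of $j$, which is bounded since $s_e|y_e|^2\le C$. The components of $\zeta$ are bounded on the box. A circuit of length less than $\delta$ lies in a block. Thus Lemma~\ref{lem:mass} bounds the contribution of $\{\sys<\delta\}$ by $O(\sqrt\delta)$, uniformly in $\epsilon>0$. By Fatou's lemma the same bound holds at $\epsilon=0$. This proves the claim.

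{\bf Step 3: Far blocks. }
We show that $\om_B=0$ for each far block $B$ which is not a bare leg. Let $B$ have $N_B$ vertices, and let $m_B$ be the number of $\theta$-edges from $B$ to long sinks. All other edges leaving $B$ are $\lambda$-edges with tail in $B$. So the count leading to~\eqref{eq:count} shows that $\om_B$ has degree $N_B-m_B$.

The tails of the $m_B$ edges are distinct vertices of kind (iii). Inside $B$, each of them has just one incoming and one outgoing $x$-edge. Every $c\in H_B$ has the same coefficient on these two edges, so $\Lambda$ and $\zeta$ do not depend on the times of these vertices. As the legs lie on a straight line, $\om_B$ is therefore pulled back from the space of differences of the other $N_B-m_B\ge1$ times. This space has dimension $N_B-m_B-1$, and hence $\om_B=0$.

{\bf Step 4: Summation. }
By Step 3 we may assume that all far blocks are bare legs. These emit no $\lambda$-edges. So $\Gamma$ consists of admissible graphs $\Gamma_p$ on the local models at the singular points, and of {\em pairs} formed by a bare leg and a long sink. The $\lambda$-edge of a pair comes from a vertex of some $\Gamma_p$, and its leg lies on a strand $a$ which meets $p+\R_{>0}$. Conversely, all such graphs occur.

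Define $\nu_n$ by pushing forward the forms~\eqref{eq:limitform} under their energies, multiplying by $w_\Gamma$, and summing over graphs and assignments. The first assertion of the proposition then holds by Step 2. Polynomial growth follows from Corollary~\ref{cor:hidden}(a). It remains to integrate $e^{-q}$, which factors over the graphs $\Gamma_p$ and the pairs.

The expression $\Theta_N\cdots\Theta_1\,dt_1\wedge\dots\wedge dt_N$ does not change when two neighbouring vertices are exchanged in both lists, unless they are legs on the same strand. It does not change for two bare legs either, because $\h$ is abelian. So we may order the vertices according to their singular points, with each long sink directly after its bare leg. The sum over the remaining orderings reassembles the domains into a product. This product has a simplex for each $\Gamma_p$, and a factor $\{\sigma_1\le\dots\le\sigma_M\}\times\R^M$ for each $p$ and each strand $a$ which carries $M$ pairs attached to $\Gamma_p$.

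For one pair we have $\zeta_j=\mathsf v\sigma-\vartheta$ with $\Im\mathsf v=1$. This is an orientation preserving isomorphism from the $(\sigma,\vartheta)$-plane to $\C$, so
$$
\int_{\R^2}e^{-|\zeta_j|^2/2\varrho_j}\,\om_j=1.
$$
The integral for $M$ pairs on the same strand is therefore $1/M!$. Contracting the $\theta$-edge of a pair in $(\theta_i^*\lambda_i^*)(-\theta_{i'}h_{i'}^{(a)})$ gives $-\lambda_i^*h_i^{(a)}$. Summing over the possible tails of its $\lambda$-edge, we see that the pair acts on $w_{\Gamma_p}$ as $-h_i^{(a)}\p_i$. It has two vertices, so it comes with one factor $\hbar$. The sum over all $\Gamma_p$ and all pairs attached to them is thus
$$
\prod_{a}\ \sum_{M\ge0}\frac{\bigl(-\hbar h_i^{(a)}\p_i\bigr)^M}{M!}\;Z_p=Z_p\bigl(\lambda-\hbar h^{(p)}\bigr),
$$
where $a$ runs over the strands meeting $p+\R_{>0}$. Since later vertices stand to the left in $\Theta_N\cdots\Theta_1$, these factors appear in the order stated in~\eqref{eq:product}. \qed

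\end{document}
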